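```latex
\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,{\rm d}}
\allowdisplaybreaks

\begin{document}

\title[Time-periodic Boltzmann equation with large forces]
{Time-periodic solutions of the Boltzmann equation with large external forces in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Boltzmann equation driven by a time-periodic external force that need not be a gradient. The known constructions of time-periodic solutions require a small force and stay close to a Maxwellian. We remove all smallness assumptions in a bounded domain with prescribed inflow, for forces that do not confine the gas. This class contains rotational fields of any amplitude, and arbitrary horizontal forces in the presence of arbitrarily weak gravity. For every such force, every periodic inflow with finite fluxes of mass, energy and entropy, and hard or soft cutoff potentials, we construct a mild and renormalized solution of the same period. It has finite energy and finite entropy production, and its outgoing mass flux equals the incoming one. The main difficulty is that periodicity cancels the entropy from the $H$-theorem, so that the DiPerna--Lions compactness theory does not apply. We replace the missing bound by a new functional inequality, which controls the collisions with a concentrated part of the gas by the entropy production and a power of the pressure. This power is low enough to be handled by Serre's compensated integrability in space-time.
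\end{abstract}

\subjclass[2020]{35Q20, 35B10, 76P05, 82C40}
\keywords{Boltzmann equation, time-periodic solution, time-periodic force, large data, entropy production, compensated integrability}

\maketitle

\section{Introduction}

\subsection{Problem}
Let $\Omega\subset\R^3$ be a bounded domain with $C^1$ boundary and outward unit normal $\mathbf n(x)$. Fix a period $T>0$ and set
\[
\T=\R/T\mathbb Z,\qquad \CO=\T\times\Omega\times\R^3,\qquad
\Sigma_\pm=\{(t,x,v)\in\T\times\partial\Omega\times\R^3:\ \pm v\cdot\mathbf n(x)>0\}.
\]
The sets $\Sigma_\pm$ carry the flux measure ${\rm d}\mu=|v\cdot\mathbf n(x)|\dd t\dd S_x\dd v$. Given a force $E\in C^1(\T\times\R^3;\R^3)$ and an inflow $g$, we look for a density $F(t,x,v)\ge0$ such that
\begin{equation}\label{BE}
\left\{
\begin{aligned}
&\CT F:=\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=Q(F,F)&&\text{in }\CO,\\
&F=g&&\text{on }\Sigma_-.
\end{aligned}
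\right.
\end{equation}
Periodicity is built into the condition $t\in\T$. The collision operator is $Q(F,F)=Q^+(F)-F\nu(F)$, where
\[
Q^+(F)=\int_{\R^3}\!\int_{\mathbb S^2}B\,F'F_*'\dd\sigma\dd v_*,\qquad
\nu(F)=\int_{\R^3}\!\int_{\mathbb S^2}B\,F_*\dd\sigma\dd v_*.
\]
Here $F_*,F',F_*'$ are the values of $F$ at $v_*,v',v_*'$, and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad
v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,\qquad
k=\frac{v-v_*}{|v-v_*|}.
\]
We treat hard and soft potentials with angular cutoff:
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma\,b(k\cdot\sigma),\qquad -3<\gamma\le1,\qquad
0\le b\in L^1(-1,1),\qquad \inf_{[-1/2,1/2]}b>0.
\end{equation}
Hard spheres correspond to $\gamma=1$ and constant $b$. The Knudsen number is arbitrary, since it can be absorbed into $b$. The inflow is only required to satisfy
\begin{equation}\label{inflow}
g\ge0,\qquad \int_{\Sigma_-}g\,(1+|v|^2+|\log g|)\dd\mu<\infty.
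\end{equation}
For instance, $g$ may be a global Maxwellian, in which case the gas is driven by the force alone.

The question is whether a periodic force can sustain a periodic state of the gas when it pushes the gas far from equilibrium. The work done by the force has to leave the system in some way. On the torus, or inside specularly reflecting walls, even a stationary force may admit no steady state \cite{AGK}. In \eqref{BE} the energy leaves through the open boundary.

\subsection{Previous works}
The time-periodic theory of the Boltzmann equation began with Ukai \cite{Ukai} and Ukai--Yang \cite{UY}, who considered a small periodic source. Duan--Ukai--Yang--Zhao \cite{DUYZ} treated a small periodic force in $\R^d$ for $d\ge5$. The case $d=3$ was solved by Duan--Ni \cite{DN}, for hard spheres and for forces that are small in $\mathcal C(\R;\dot B^{-3/2}_{2,\infty}\cap\dot H^N)$. Duan--Ni--Yang \cite{DNY} then extended this result to the Vlasov-Poisson-Boltzmann system, and their paper is the starting point of the present one. Both works allow non-potential forces, the model case in \cite{DN} being
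\begin{equation}\label{rot}
E=\epsilon\,\frac{(-x_2,x_1,0)}{\langle x\rangle^{2m}},\qquad |\epsilon|\ll1 .
\end{equation}
In bounded domains, a small periodic variation of the wall temperature was studied in \cite{DWZ}, and a small periodic motion of a wall in \cite{DZ}. All these solutions are close to a Maxwellian. The proofs in \cite{DN,DNY} follow Serrin \cite{Serrin} and obtain the periodic solution from its asymptotic stability, which cannot be expected for large forces.

For large data, the Cauchy problem was solved by DiPerna--Lions \cite{DL}. See Hamdache \cite{Ham} for bounded domains, and Lions \cite{Lions} for strong compactness and for force fields. This theory rests on a bound for $\iint F\log F\dd x\dd v$, which is inherited from the initial datum. No such bound is available for periodic solutions. Periodic weak solutions with large data are known for barotropic compressible fluids \cite{FMPS} and for collisionless plasmas \cite{Bos}, where the pressure law or the maximum principle supplies the integrability of the density.

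The closest large-data results for the Boltzmann equation concern the stationary problem without force, and are due to Arkeryd and Nouri. They introduced the idea of drawing compactness from the entropy production instead of the entropy \cite{AN95}. They solved the problem in a slab \cite{AN00} and between coaxial cylinders \cite{AN05}. In multidimensional domains their results require a kernel that is truncated for small velocities \cite{AN02,AN25}.

Finally, Serre \cite{Serre} discovered that the determinant of a positive symmetric tensor with controlled divergence has improved integrability. He applied this to the Cauchy problem for kinetic equations, and suggested that it should be combined with the $H$-theorem. The proof below carries out such a combination.

\subsection{Main results}
The only structural hypothesis concerns the geometry of the force. It places no restriction on its size or its curl.

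\begin{defn}\label{D1}
The force $E$ is \emph{non-confining} in $\Omega$ if there are a function $\psi=a_0(t,x)+a(t,x)\cdot v$ with coefficients in $C^1(\T\times\overline\Omega)$, a continuous function $w:\overline\Omega\to[0,\infty)$ and a constant $C$ such that
\begin{equation}\label{H}
\CT\psi\ge|v|^2+w(x),\qquad |E(t,x)|^2\le Cw(x)\qquad\text{on }\overline\CO,
\end{equation}
and the set $\{w=0\}$ has zero two-dimensional Hausdorff measure.
\end{defn}

Only the values of $E$ on $\T\times\overline\Omega$ matter, so we assume that $E$ has compact support. Let $Z_s$ be the flow of the vector field $(1,v,E)$ on $\T\times\R^3\times\R^3$. For $z\in\Sigma_-$ let
\[
\tau(z)=\inf\{s>0:Z_s(z)\notin\CO\}.
\]
We call $\{Z_s(z):0\le s\le\tau(z)\}$ the characteristic issued from $z$. For a non-confining force, almost all characteristics are finite, and they cover $\CO$ up to a null set (Lemma \ref{L2.1}). As in \cite{DL}, we use the following notion of solution.

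\begin{defn}
A measurable function $F\ge0$ is a \emph{$T$-periodic mild solution} of \eqref{BE} if, for $\mu$-a.e. $z\in\Sigma_-$, the functions $Q^+(F)$ and $F\nu(F)$ are integrable along the characteristic issued from $z$, and
\begin{equation}\label{mild}
F(Z_s(z))=g(z)+\int_0^sQ(F,F)(Z_r(z))\dd r,\qquad 0\le s\le\tau(z).
\end{equation}
The value at $s=\tau(z)$ defines $F$ on $\Sigma_+$.
\end{defn}

The entropy production is
\[
D(F)=\frac14\iiint B\,(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\dd\sigma\dd v_*\dd v .
\]

\begin{thm}\label{Th1}
Let $T>0$, assume \eqref{kernel} and \eqref{inflow}, and let $E$ be non-confining in $\Omega$. Then \eqref{BE} has a $T$-periodic mild solution $F$ with the following properties.
\begin{itemize}
\item[(i)] (Bounds) One has
\begin{equation}\label{bounds}
\int_\CO(w+|v|^2)F\dd t\dd x\dd v+\int_{\Sigma_+}F\,(1+|v|^2+|\log F|)\dd\mu<\infty .
\end{equation}
In particular, $F$ has finite mass if $w>0$ on $\overline\Omega$.
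\item[(ii)] (Mass balance and $H$-theorem) One has
\begin{gather}
\int_{\Sigma_+}F\dd\mu=\int_{\Sigma_-}g\dd\mu,\label{massbal}\\
\int_{\T\times\Omega}D(F)\dd t\dd x+\int_{\Sigma_+}F\log F\dd\mu\le\int_{\Sigma_-}g\log g\dd\mu.\label{Hthm}
\end{gather}
\item[(iii)] (Renormalized equation) The functions $Q^+(F)/(1+F)$ and $\nu(F)$ are integrable on $\CO\cap\{w>1/R,\ |v|<R\}$ for every $R\ge1$, and
\[
\CT\log(1+F)=\frac{Q(F,F)}{1+F}\qquad\text{in }\mathcal D'(\CO\cap\{w>0\}).
\]
\item[(iv)] (Positivity) If $g>0$ a.e., then $F>0$ a.e.
\end{itemize}
If $E$ and $g$ are independent of $t$, then $F$ can be chosen independent of $t$.
\end{thm}

The hypothesis is easy to check in concrete cases.

\begin{cor}\label{Cor1}
Assume \eqref{kernel} and \eqref{inflow}. Theorem \ref{Th1} applies to each of the following forces, whatever its size and its period.
\begin{itemize}
\item[(a)] (Non-attracting forces) $x\cdot E\ge0$ on $\T\times\overline\Omega$, and $E(\cdot,x)\not\equiv0$ for every $x\in\overline\Omega$.
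\item[(b)] (Rotational forces) $E=\lambda(t)E_0(x)$, where $\lambda\in C^1(\T)$ is not identically zero, $x\cdot E_0=0$, and $\{E_0=0\}\cap\overline\Omega$ has zero two-dimensional Hausdorff measure.
\item[(c)] (Forces with a mean drift) For some unit vector $e$, one has $\int_0^T\min_{x\in\overline\Omega}e\cdot E(t,x)\dd t>0$.
\end{itemize}
In cases {\rm(a)} and {\rm(c)} the solution has finite mass. In case {\rm(b)} the weight $w$ is a multiple of $|E_0|^2$.
\end{cor}

\begin{rem}
Case {\rm(b)} contains the field \eqref{rot}, with the small constant $\epsilon$ replaced by any nonzero periodic $C^1$ function of time. In case {\rm(c)} the two components of $E$ orthogonal to $e$ are completely free. Thus {\rm(c)} covers any horizontal periodic force together with arbitrarily weak gravity, and any periodic force together with a sufficiently strong constant field.
\end{rem}

\begin{rem}
For $w>0$, Definition \ref{D1} has a dual formulation that explains its name. The functions $\CT\psi/(1+|v|^2)$ form a linear space of continuous functions on the compact space obtained from $\overline\CO$ by adding a sphere at $|v|=\infty$. By the Hahn--Banach theorem, this space contains a positive function if and only if no probability measure annihilates it. Such a measure describes a periodic distribution of gas that obeys the balance laws of mass and momentum with no flux through $\partial\Omega$. So the condition says that the force cannot hold any gas in $\overline\Omega$ by itself.
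\end{rem}

\subsection{Contributions and beyond}
\begin{itemize}
\item To our knowledge, Theorem \ref{Th1} is the first existence theorem for time-periodic solutions of the three-dimensional Boltzmann equation in which nothing is small. The force, the inflow, the period and the Knudsen number are of arbitrary size. The domain need not be convex, and the collision kernel is not truncated.

\item The main new tool is the inequality of Proposition \ref{P4.1}. It lets us pass to the limit in the time-dependent equation with no bound on the entropy, and with no weak compactness of the densities in $L^1$.

\item The theorem does not contain the results of \cite{DN,DNY}. It does not cover the whole space, confining forces, or forces that vanish for all times on an open set. It makes no claim of uniqueness or stability. It also leaves the Poisson coupling open, for the following reason. Our approximate solutions converge almost everywhere, but we cannot exclude that part of their mass concentrates. We prove that such a part has no effect on the collision terms or on the mass flux through the boundary. It would, however, remain as a charge in the Poisson equation. For the same reason we do not assert the local conservation laws for $F$.
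\end{itemize}

\subsection{Strategies in the proofs}
\begin{itemize}
\item We solve a periodic problem with a bounded collision operator by Schauder's theorem. The multiplier $\psi$ bounds the kinetic energy and the weighted mass, and hence the work of the force, by the momentum flux through the boundary. Since the mass flux is prescribed, the momentum flux grows at most like the square root of the energy flux. The energy balance therefore closes for forces of any size. The $H$-theorem then bounds the entropy production. Virial multipliers of this kind are classical; see \cite{Bos} for the periodic Vlasov equation.

\item Let $\rho$ be the density, and let $p$ be the geometric mean of the eigenvalues of the pressure tensor. For bounded velocities and $L\ge2$ we prove
\[
\iint|v-v_*|^2\min\{f,1\}f_*\dd v\dd v_*\lesssim\frac{D(f)}{\log L}+\sqrt L\,\min\{\rho,p^{7/5}\}.
\]
The idea is that a collision with a concentrated part of the gas either produces a lot of entropy, or is balanced by inverse collisions. The inverse collisions need many particles with well spread velocities, and hence a high pressure. Serre's theorem bounds $\rho^{1/3}p$ in $L^1_{t,x}$. Since $7/5<3/2$, the last term above is then equi-integrable. It follows that large values of the approximate solutions can be discarded inside the renormalized collision terms.

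\item Velocity averaging identifies the limits of the truncated collision terms. The Young measure of the sequence then solves a linear transport problem, and its variance satisfies a Gr\"onwall inequality along the characteristics. The variance vanishes on $\Sigma_-$, so the convergence is strong.
\end{itemize}

\subsection{Outline of this paper}
Section \ref{sec2} collects notation and basic facts on the characteristics and the collision operator. In Section \ref{sec3} we construct approximate periodic solutions and prove the a priori estimates. Section \ref{sec4} contains the functional inequality and its consequences. Theorem \ref{Th1} and Corollary \ref{Cor1} are proved in Section \ref{sec5}. The two results quoted from the literature are stated in Appendix \ref{app}.

\section{Preliminaries}\label{sec2}

\subsection{Notations}
From now on the hypotheses of Theorem \ref{Th1} are in force. Constants $C$ may depend on $\Omega,T,B,E,\psi,w,g$, and any further dependence is shown by a subscript. Lebesgue measure is often omitted from integrals. For $R\ge1$ we set
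\[
\BB_R=\{v\in\R^3:|v|<R\},\qquad U_R=\T\times\{x\in\Omega:w(x)>1/R\},\qquad \CO_R=U_R\times\BB_R .
\]
The sets $\CO_R$ exhaust $\CO$ up to a null set.

For $f=f(v)\ge0$ with $(1+|v|^2)f\in L^1$ and $f\not\equiv0$, we put
\[
\rho=\int f\dd v,\qquad u=\frac1\rho\int vf\dd v,\qquad P=\int(v-u)\otimes(v-u)f\dd v,\qquad p=(\det P)^{1/3}.
\]
The matrix $P$ is positive definite. For $f\equiv0$ we put $\rho=p=0$. The arithmetic-geometric mean inequality and the Schur complement formula give
\begin{equation}\label{det}
p\le\int|v|^2f\dd v,\qquad \det\int(1,v)\otimes(1,v)f\dd v=\rho\,p^3 .
\end{equation}

\subsection{The characteristics}
The integration formula below is classical, cf.~\cite{Bardos}, once trapped trajectories are known to be negligible.

\begin{lem}\label{L2.1}
{\rm(i)} There is $C_0$ such that $|v|$ varies by at most $C_0$ along any arc of the flow contained in $\overline\CO$.

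{\rm(ii)} For $\mu$-a.e. $z\in\Sigma_-$, the time $\tau(z)$ is finite, $Z_{\tau(z)}(z)\in\Sigma_+$, and $w>0$ on the whole characteristic issued from $z$. The map $z\mapsto Z_{\tau(z)}(z)$ carries $\mu|_{\Sigma_-}$ to $\mu|_{\Sigma_+}$. For measurable $h\ge0$,
\begin{equation}\label{Fub}
\int_\CO h=\int_{\Sigma_-}\int_0^{\tau(z)}h(Z_s(z))\dd s\dd\mu(z).
\end{equation}
\end{lem}

\begin{proof}
Let $v_1,v_2$ be the velocities at the ends of an arc in $\overline\CO$. By \eqref{H},
\begin{equation}\label{arc}
\int(|v|^2+w)\dd s\le\int\CT\psi\dd s\le C(1+|v_1|+|v_2|).
\end{equation}
Moreover $|\CT|v|^2|=2|E\cdot v|\le C(|v|^2+w)$. Hence $\big||v_1|^2-|v_2|^2\big|\le C(1+|v_1|+|v_2|)$, which gives (i).

The flow is $C^1$ and preserves Lebesgue measure. Let $N_\pm$ be the set of points whose forward, respectively backward, trajectory stays in $\overline\CO$. Along such a half-trajectory the velocity is Lipschitz, and it is square integrable by (i) and \eqref{arc}. So it tends to zero. For each $\delta>0$, every point of $N_\pm$ therefore lies in $Z_{\mp j}(\overline\CO\cap\{|v|<\delta\})$ for all large integers $j$. Fatou's lemma gives $|N_\pm|\le C\delta^3$, so that $|N_\pm|=0$.

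The map $(z,s)\mapsto Z_s(z)$ on $\partial\CO\times\R$ is a $C^1$ map between manifolds of dimension seven. Its Jacobian is $|v\cdot\mathbf n(x)|$, where $z=(t,x,v)$. By Sard's theorem, the trajectories that meet $\partial\CO\setminus(\Sigma_+\cup\Sigma_-)$ fill a null set. The trajectories that meet $\{w=0\}$ also fill a null set. Indeed, their union is a locally Lipschitz image of $\{w=0\}\times\R^5$, which has zero seven-dimensional Hausdorff measure.

Thus $(z,s)\mapsto Z_s(z)$ maps $\{z\in\Sigma_-,\ 0<s<\tau(z)\}$ injectively onto a subset of $\CO$ of full measure, and \eqref{Fub} is the change of variables formula. Applying \eqref{Fub} to the null sets above gives the almost everywhere statements. The analogue of \eqref{Fub} holds on $\Sigma_+$ with the backward flow. Apply both formulas to a function of the exit point divided by the total transit time. This shows that the exit map preserves $\mu$.
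\end{proof}

If $f$ is absolutely continuous along almost every characteristic, $\CT f$ denotes its derivative along them. When $\CT f\in L^1(\CO)$ and $f\in L^1(\Sigma_-,{\rm d}\mu)$, Lemma \ref{L2.1} gives $f\in L^1(\Sigma_+,{\rm d}\mu)$ and Green's formula
\begin{equation}\label{Green}
\int_{\Sigma_+}f\dd\mu-\int_{\Sigma_-}f\dd\mu=\int_\CO\CT f .
\end{equation}
Applying this to the product of $f$ with a test function, we see that $\CT f$ is the distributional derivative on any open set where $f$ and $\CT f$ are locally integrable.

\subsection{Some properties of the collision operator}
For $n\in\mathbb N\cup\{\infty\}$ let
\[
B_n=B\,\one_{\{|v|^2+|v_*|^2\le n^2\}}.
\]
We write $Q_n^+$, $\nu_n$, $D_n$ for the quantities built with $B_n$, and $Q_n(f)=Q_n^+(f)-f\nu_n(f)$. The measure $B_n\dd\sigma\dd v_*\dd v$ is invariant under $(v,v_*,\sigma)\mapsto(v_*,v,-\sigma)$ and under the pre-post collisional change of variables $(v,v_*,\sigma)\mapsto(v',v_*',k)$. Hence, for $n<\infty$ and bounded $f\ge0$,
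\begin{equation}\label{inv}
\int Q_n(f)\,(1,v,|v|^2)\dd v=0,\qquad\text{and}\qquad \int Q_n(f)\log f\dd v=-D_n(f)\quad\text{if }\inf f>0 .
\end{equation}
Let $d(y,y')=(y-y')\log(y/y')$, with $d(0,0)=0$ and $d=\infty$ if exactly one argument vanishes. This function is non-negative and lower semicontinuous. Distinguishing the cases $y'\le Ly$ and $y'>Ly$, we find
\begin{equation}\label{Ark}
y'\le Ly+\frac{d(y,y')}{\log L},\qquad L>1 .
\end{equation}

The next lemma is a form of the compactness of the gain term discovered by Lions \cite{Lions}. We give a short proof by Fourier transform, in the spirit of \cite{BD}.

\begin{lem}\label{L2.2}
Let $f_j\ge0$ converge to $f$ weakly-$*$ in $L^\infty(\CO)$, and let $\CT f_j$ be bounded in $L^1(\CO_R)$ for every $R$. Then, for all $n\in\mathbb N\cup\{\infty\}$ and $\Lambda,R\ge1$,
\[
Q_n^+(f_j\one_{\BB_\Lambda})\to Q_n^+(f\one_{\BB_\Lambda}),\qquad
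\nu_n(f_j\one_{\BB_\Lambda})\to\nu_n(f\one_{\BB_\Lambda})\qquad\text{in }L^1(\T\times\Omega\times\BB_R).
\]
\end{lem}

\begin{proof}
It suffices to argue along subsequences. We have $(\partial_t+v\cdot\nabla_x)f_j=\CT f_j-\nabla_v\cdot(Ef_j)$. Apply Lemma \ref{LA.2} to a countable family of test functions that is dense in $L^1(\R^3)$. We may then assume that, for a.e. $(t,x)$, the functions $h_j=f_j(t,x,\cdot)\one_{\BB_\Lambda}$ converge weakly-$*$ in $L^\infty(\R^3)$ to $h=f(t,x,\cdot)\one_{\BB_\Lambda}$. Fix such a point. Since $|v-v_*|^\gamma$ is locally integrable, $\nu_n(h_j)\to\nu_n(h)$ pointwise. Since $h_j\otimes h_j\to h\otimes h$ weakly-$*$, the pre-post collisional change of variables gives $Q_n^+(h_j)\to Q_n^+(h)$ in the sense of distributions.

The functions $Q_n^+(h_j)$ are uniformly bounded and supported in $\BB_{2\Lambda}$. In the variables $y=(v+v_*)/2$ and $\eta=v-v_*$, their Fourier transforms are
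\[
\widehat{Q_n^+(h_j)}(\xi)=\int_{\BB_{2\Lambda}}|\eta|^\gamma\,m(\eta,\xi)\,\widehat{\Phi_{j,\eta}}(\xi)\dd\eta,\qquad
m(\eta,\xi)=\int_{\mathbb S^2}b\Big(\frac\eta{|\eta|}\cdot\sigma\Big)e^{-\frac i2|\eta|\xi\cdot\sigma}\dd\sigma,
\]
where $\Phi_{j,\eta}(y)=h_j(y+\frac\eta2)h_j(y-\frac\eta2)\one_{\{2|y|^2+|\eta|^2/2\le n^2\}}$ is uniformly bounded in $L^2_y$. The Fourier transform of an integrable density on the sphere vanishes at infinity: this holds for smooth densities by stationary phase, and in general by approximation. By rotation invariance, $|m(\eta,\xi)|\le\omega(|\eta||\xi|)$ for a bounded non-increasing function $\omega$ that tends to zero. Minkowski's inequality and Plancherel's theorem give
\[
\sup_j\big\|\widehat{Q_n^+(h_j)}\big\|_{L^2(|\xi|>N)}\le C_\Lambda\sup_j\|h_j\|_{L^\infty}^2\int_{\BB_{2\Lambda}}|\eta|^\gamma\omega(N|\eta|)\dd\eta\to0\qquad\text{as }N\to\infty .
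\]
Hence $Q_n^+(h_j)\to Q_n^+(h)$ in $L^2(\R^3)$. Dominated convergence in $(t,x)$ finishes the proof.
\end{proof}

\section{Approximate time-periodic solutions}\label{sec3}

\subsection{Construction}
For $n\in\mathbb N$ we consider
\begin{equation}\label{app-eq}
\CT F_n=Q_n(G_n)\ \text{ in }\CO,\qquad G_n=\min\{F_n,n\},\qquad
F_n=g_n:=\min\{g,n\}\one_{\BB_n}\ \text{ on }\Sigma_- .
\end{equation}
Saturating the density inside the collision operator is a device used by Arkeryd and Nouri. It preserves both the conservation laws and the $H$-theorem.

\begin{lem}\label{L3.1}
Problem \eqref{app-eq} has a solution $F_n\ge0$ that is absolutely continuous along almost every characteristic. It vanishes for $|v|>n+C_0$, and $F_n\CT\psi\in L^1(\CO)$. If $E$ and $g$ are independent of $t$, then so is $F_n$.
\end{lem}

\begin{proof}
Choose $K_n$ such that $Q_n^+(f)$ and $\nu_n(f)$ are at most $K_n\one_{\BB_n}$ whenever $0\le f\le n$. Let $\mathcal C$ be the closed convex set of pairs $(A,N)\in L^1(\CO)^2$ with $0\le A,N\le K_n\one_{\BB_n}$. Given such a pair, we solve the ordinary differential equation
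\[
\CT F=A-N\min\{F,n\},\qquad F|_{\Sigma_-}=g_n,
\]
along almost every characteristic. The solution is unique, non-negative and measurable. We set $G=\min\{F,n\}$ and $\mathcal S(A,N)=(Q_n^+(G),\nu_n(G))\in\mathcal C$.

Since $\min\{\cdot,n\}$ is non-decreasing, the solutions for two pairs satisfy
\[
\sup_{0\le s\le\tau(z)}|F-\widetilde F|(Z_s(z))\le\int_0^{\tau(z)}\big(|A-\widetilde A|+n|N-\widetilde N|\big)(Z_r(z))\dd r .
\]
By \eqref{Fub}, convergence of the pairs in $L^1$ implies a.e. convergence of $G$ along a subsequence. So $\mathcal S$ is continuous, by dominated convergence. Next, $0\le G\le n$ and $|\CT G|\le(1+n)K_n$, and $\mathcal S(A,N)$ depends only on $G\one_{\BB_n}$. By Lemma \ref{L2.2}, $\mathcal S(\mathcal C)$ is relatively compact. Schauder's theorem gives a fixed point, hence a solution $F_n$. If the data are independent of $t$, we apply the same argument to the time-independent pairs in $\mathcal C$.

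The function $F_n$ vanishes on every characteristic that does not meet $\{|v|<n\}$. On the other characteristics we have $|v|\le n+C_0$ and $F_n\le n+K_n\tau$, and \eqref{arc} gives $\int_0^\tau\CT\psi\dd s\le C_n$. Therefore
\[
0\le\int_\CO F_n\CT\psi\le C_n\int_{\Sigma_-\cap\{|v|\le n+C_0\}}(1+\tau)\dd\mu .
\]
The right-hand side is finite, by \eqref{Fub} applied to $\one_{\{|v|\le n+2C_0\}}$.
\end{proof}

\subsection{A priori estimates}
We first control the work of the force.

\begin{lem}\label{L3.2}
One has $\int_{\Sigma_+}F_n\dd\mu=\int_{\Sigma_-}g_n\dd\mu$ and
\begin{equation}\label{mom}
\int_\CO(w+|v|^2)F_n+\int_{\Sigma_+}(1+|v|^2)F_n\dd\mu\le C.
\end{equation}
In particular,
\begin{equation}\label{locmom}
\int_{U_R\times\R^3}(1+|v|^2)F_n\le C_R .
\end{equation}
\end{lem}

\begin{proof}
Put $Y=\int_\CO(w+|v|^2)F_n$, which is finite by Lemma \ref{L3.1} and \eqref{H}, and put $Y_+=\int_{\Sigma_+}|v|^2F_n\dd\mu$. We apply \eqref{Green} to $F_n$, $|v|^2F_n$ and $\psi F_n$. The collision terms vanish by \eqref{inv}. The first choice gives the mass balance. The second gives
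\[
Y_+=\int_{\Sigma_-}|v|^2g_n\dd\mu+2\int_\CO E\cdot v\,F_n\le C+CY .
\]
The third, together with the mass balance and the Cauchy--Schwarz inequality, gives
\[
Y\le\int_\CO F_n\CT\psi=\int_{\Sigma_+}\psi F_n\dd\mu-\int_{\Sigma_-}\psi g_n\dd\mu\le C+CY_+^{1/2}.
\]
Hence $Y\le C+CY^{1/2}$, and \eqref{mom} follows.
\end{proof}

The entropy associated with \eqref{app-eq} is the convex function
\[
H_n(y)=\int_0^y\log\min\{r,n\}\dd r=
\begin{cases}y\log y-y,&0\le y\le n,\\ y\log n-n,&y>n.\end{cases}
\]
The function $y\mapsto H_n(y)+|v|y$ is smallest at $y=e^{-|v|}$, so that
\begin{equation}\label{hn}
\mathfrak h_n:=H_n(F_n)+|v|F_n+e^{-|v|}\ge0 .
\end{equation}

\begin{lem}\label{L3.3}
One has
\begin{equation}\label{ent-n}
\int_{\T\times\Omega}D_n(G_n)+\int_{\Sigma_+}H_n(F_n)\dd\mu\le\int_{\Sigma_-}(g_n\log g_n-g_n)\dd\mu .
\end{equation}
Consequently,
\begin{equation}\label{Dbound}
\int_{\T\times\Omega}D_n(G_n)+\int_{\Sigma_+}\mathfrak h_n\dd\mu\le C .
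\end{equation}
\end{lem}

\begin{proof}
For $0<\varepsilon<\frac12$ let $H_{n,\varepsilon}(y)=\int_0^y\log(\varepsilon+\min\{r,n\})\dd r$. This is a Lipschitz function of class $C^1$. By \eqref{Green},
\[
\int_{\Sigma_+}H_{n,\varepsilon}(F_n)\dd\mu-\int_{\Sigma_-}H_{n,\varepsilon}(g_n)\dd\mu=\int_\CO Q_n(G_n)\log(\varepsilon+G_n).
\]
We have $|Q_n(G_n)-Q_n(\varepsilon+G_n)|\le C_n\varepsilon\one_{\BB_n}$. By \eqref{inv}, the right-hand side therefore equals $-\int D_n(\varepsilon+G_n)$, up to an error of at most $C_n\varepsilon|\log\varepsilon|$. We let $\varepsilon\to0$, using monotone convergence on the boundary and Fatou's lemma in the interior. This gives \eqref{ent-n}. Then \eqref{Dbound} follows from \eqref{inflow} and \eqref{mom}.
\end{proof}

\subsection{A priori estimate for the pressure}
Let $\rho_n$ and $p_n$ be the quantities $\rho$ and $p$ of the function $G_n(t,x,\cdot)$.

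\begin{lem}\label{L3.4}
For every $R\ge1$,
\begin{equation}\label{press}
\int_{U_R}\min\{\rho_n,p_n^{7/5}\}^{22/21}\le\int_{U_R}\rho_n^{1/3}p_n\le C_R .
\end{equation}
\end{lem}

\begin{proof}
The first inequality holds because $\frac13+\frac57=\frac{22}{21}$. For the second, choose $0\le\zeta\in C_c^\infty(\R\times(\R^3\setminus\{w=0\}))$ equal to $1$ on $[0,T]\times\{w\ge1/R\}$. We regard $F_n$ as a periodic function of $t\in\R$, and define on $\R^4$ the positive semi-definite tensor
\[
\mathcal A_n=\zeta\,\one_\Omega\int(1,v)\otimes(1,v)F_n\dd v .
\]
For $\varphi\in C_c^\infty(\R^4;\R^4)$, the function $\phi=\zeta\,\varphi\cdot(1,v)$ is a collision invariant, and
\[
\CT\phi=\zeta\,\nabla_{t,x}\varphi:(1,v)\otimes(1,v)+\big(\varphi\cdot(1,v)\big)\CT\zeta+\zeta\,\varphi\cdot(0,E).
\]
Apply \eqref{Green} to $F_n\sum_{j\in\mathbb Z}\phi(t+jT,x,v)$. Since $w$ has a positive lower bound where $\zeta\one_\Omega\ne0$, the bound \eqref{mom} gives
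\[
\Big|\int_{\R^4}\mathcal A_n:\nabla_{t,x}\varphi\Big|\le C_R\|\varphi\|_{L^\infty}.
\]
Thus ${\rm Div}\,\mathcal A_n$ is a measure of total mass at most $C_R$, and Lemma \ref{LA.1} gives $\int(\det\mathcal A_n)^{1/3}\le C_R$. The determinant is monotone on positive semi-definite matrices, and $G_n\le F_n$. By \eqref{det}, $\rho_np_n^3\le\det\mathcal A_n$ on $U_R$.
\end{proof}

\section{Compactness of the collision terms}\label{sec4}

\subsection{A new inequality for the entropy production}
In this subsection $f$ is a function of $v$ only. For a measurable set $A\subset\BB_R$ let
\[
J_R(f;A)=\int_A\int_{\BB_R}|v-v_*|^2\min\{f(v),1\}\,f(v_*)\dd v\dd v_* .
\]

\begin{prop}\label{P4.1}
Let $R\ge1$, $2R\le n\le\infty$ and $L\ge2$. For every $f\ge0$ with $(1+|v|^2)f\in L^1(\R^3)$ and every measurable $A\subset\BB_R$,
\begin{equation}\label{key}
J_R(f;A)\le C_R\bigg(\frac{D_n(f)}{\log L}+\sqrt L\,\min\big\{\rho,\ p^{7/5},\ p^{3/2}|A|^{1/6}\big\}\bigg).
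\end{equation}
\end{prop}

\begin{proof}
We may assume that $f\not\equiv0$. The bound $J_R(f;A)\le C_R\,\rho$ is immediate, so two bounds remain.

\medskip\noindent\textbf{Step 1. A large set of collision parameters.}
Let $e$ be a unit eigenvector of $P$ for its least eigenvalue, and let $\ell(v)=(v-u)\cdot e$. Then
\begin{equation}\label{ell}
\int\ell^2f\dd v\le p .
\end{equation}
For $v\ne v_*$ put $r=|v-v_*|/2$ and $m=\ell((v+v_*)/2)$. We have
\[
|\ell(v')\ell(v_*')|=\big|m^2-r^2(\sigma\cdot e)^2\big|\ge\big(|m|-r|\sigma\cdot e|\big)^2 .
\]
For the uniform probability on $\mathbb S^2$, both $|\sigma\cdot e|$ and $|\sigma\cdot k|$ are uniformly distributed on $[0,1]$. So the event $\big||\sigma\cdot e|-|m|/r\big|<\frac18$ has probability at most $\frac14$, and the event $|k\cdot\sigma|\le\frac12$ has probability $\frac12$. Hence the set
\[
S(v,v_*)=\Big\{\sigma\in\mathbb S^2:\ |k\cdot\sigma|\le\tfrac12,\quad |v-v_*|^2\le256\,|\ell(v')\ell(v_*')|\Big\}
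\]
has area at least $\pi$.

\medskip\noindent\textbf{Step 2. The estimate of the inverse collisions.}
For $\sigma\in S(v,v_*)$,
\[
|v-v_*|^2\sqrt{f'f_*'}\le128\big[(\ell^2f)(v')+(\ell^2f)(v_*')\big].
\]
We fix $(v_*,\sigma)$ and change variables $v\mapsto v'$, as in \cite{ADVW}. On $\{|k\cdot\sigma|\le\frac12\}$ the Jacobian is $(1+k\cdot\sigma)/8\ge1/16$. The map is injective there, because $y=2(v'-v_*)$ determines $|v-v_*|=|y|^2/(2y\cdot\sigma)$, and then $v-v_*=y-|v-v_*|\sigma$. Replacing $\sigma$ by $-\sigma$, we get the same facts for $v\mapsto v_*'$. By \eqref{ell}, for every $v_*$,
\begin{equation}\label{invcoll}
\int_{\R^3}\int_{S(v,v_*)}|v-v_*|^2\sqrt{f'f_*'}\dd\sigma\dd v\le Cp .
\end{equation}

\medskip\noindent\textbf{Step 3. The use of the entropy production.}
If $ff_*>Lf'f_*'$, then $ff_*\le2d(ff_*,f'f_*')/\log L$. Otherwise $\min\{f,1\}f_*\le\sqrt f\,f_*\le\sqrt{Lf_*}\sqrt{f'f_*'}$. In both cases,
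\[
\min\{f,1\}f_*\le\frac{2\,d(ff_*,f'f_*')}{\log L}+\sqrt{Lf_*}\sqrt{f'f_*'} .
\]
We multiply by $|v-v_*|^2$ and integrate over $\sigma\in S(v,v_*)$, $v\in\BB_R$ and $v_*\in A$. On this set $|v-v_*|^2\le C_RB_n$, by \eqref{kernel} and $n\ge2R$. Step 1 and \eqref{invcoll} give
\begin{equation}\label{step3}
J_R(f;A)\le C_R\frac{D_n(f)}{\log L}+C\sqrt L\,p\int_A\sqrt f\dd v .
\end{equation}

\medskip\noindent\textbf{Step 4. The ellipsoid of the pressure tensor.}
Let $q(v)=(v-u)\cdot P^{-1}(v-u)$, so that $\int qf\dd v=3$. The substitution $v=u+P^{1/2}y$ has Jacobian $p^{3/2}$, and it turns $A$ into a set $\widetilde A$ of measure $p^{-3/2}|A|$. Among sets of given measure, the centered ball maximizes the integral of $|y|^{-2}$. Hence
\[
\Big(\int_A\sqrt f\dd v\Big)^2\le3\int_A\frac{{\rm d}v}q=3p^{3/2}\int_{\widetilde A}\frac{{\rm d}y}{|y|^2}\le Cp\,|A|^{1/3}.
\]
Inserting this into \eqref{step3}, we obtain
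\begin{equation}\label{step4}
J_R(f;A)\le C_R\frac{D_n(f)}{\log L}+C\sqrt L\,p^{3/2}|A|^{1/6}.
\end{equation}
Finally, split $A$ into $A_1=A\cap\{q\le p^{-7/5}\}$ and $A_2=A\setminus A_1$. We have $|A_1|\le Cp^{3/2}p^{-21/10}=Cp^{-3/5}$. So the last term in \eqref{step4}, written for $A_1$, is at most $C\sqrt L\,p^{7/5}$. By Chebyshev's inequality $\int_{A_2}f\le3p^{7/5}$, so that $J_R(f;A_2)\le C_R\,p^{7/5}$. This proves \eqref{key}.
\end{proof}

\subsection{Removal of the large values}
We return to the approximate solutions.

\begin{lem}\label{L4.2}
Let $R,R_1\ge1$ and $A_{n,\Lambda}(t,x)=\{v\in\BB_{R_1}:G_n(t,x,v)>\Lambda\}$. Then
\[
\lim_{\Lambda\to\infty}\ \sup_{n\ge2R_1}\int_{U_R}J_{R_1}(G_n;A_{n,\Lambda})=0 .
\]
\end{lem}

\begin{proof}
Let $e_n=\int(1+|v|^2)G_n\dd v$. Then $p_n\le e_n$ and $|A_{n,\Lambda}|\le e_n/\Lambda$. Where $e_n\le\Lambda^{1/20}$, this gives
\[
p_n^{3/2}|A_{n,\Lambda}|^{1/6}\le e_n^{5/3}\Lambda^{-1/6}\le\Lambda^{-1/12}.
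\]
By \eqref{locmom}, the remaining part of $U_R$ has measure at most $C_R\Lambda^{-1/20}$. By \eqref{press} and H\"older's inequality, the integral of $\min\{\rho_n,p_n^{7/5}\}$ over that part is at most $C_R\Lambda^{-1/440}$. Proposition \ref{P4.1} and \eqref{Dbound} now give, for $\Lambda\ge1$,
\[
\int_{U_R}J_{R_1}(G_n;A_{n,\Lambda})\le C_{R,R_1}\Big(\frac1{\log L}+\sqrt L\,\Lambda^{-1/440}\Big).
\]
We let $\Lambda\to\infty$ and then $L\to\infty$.
\end{proof}

For $1\le\Lambda<n$ we define the truncation
\[
F_n^\Lambda=\min\{F_n,\Lambda\}\one_{\BB_\Lambda}\le G_n .
\]

\begin{prop}\label{P4.3}
For every $R\ge1$,
\begin{align}
\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\int_{\CO_R}\min\{G_n,1\}\,\nu_n(G_n-F_n^\Lambda)&=0,\label{loss}\\
\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\int_{\CO_R}\frac{Q_n^+(G_n)-Q_n^+(F_n^\Lambda)}{1+F_n}&=0.\label{gain}
\end{align}
Both integrands are non-negative.
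\end{prop}

\begin{proof}
Let $\Lambda\ge R_1\ge2R$ and $0<\delta<1$. The value of $G_n-F_n^\Lambda$ at $v_*$ is at most $G_n(v_*)$, and it vanishes unless $|v_*|\ge R_1$ or $v_*\in A_{n,\Lambda}$. We split the integral in \eqref{loss} into three regions.
\begin{itemize}
\item Where $|v_*|\ge R_1$, we have $|v-v_*|\ge1$, and so $|v-v_*|^\gamma\le2|v_*|^2/R_1$.
\item Where $|v-v_*|<\delta$, the integral of $|v-v_*|^\gamma$ in $v$ is $C\delta^{3+\gamma}$.
\item Elsewhere, $v_*\in A_{n,\Lambda}$ and $|v-v_*|^\gamma\le\delta^{\gamma-2}|v-v_*|^2$.
\end{itemize}
By \eqref{locmom}, the integral in \eqref{loss} is thus at most
\[
C_R\big(R_1^{-1}+\delta^{3+\gamma}\big)+C\delta^{\gamma-2}\int_{U_R}J_{R_1}(G_n;A_{n,\Lambda}).
\]
We apply Lemma \ref{L4.2}, and then let $R_1\to\infty$ and $\delta\to0$. This proves \eqref{loss}.

To prove \eqref{gain}, let $L>1$, $\Lambda_1\ge1$ and $\Lambda>R+\Lambda_1$. We write $G=G_n$. Let $\chi$ be the indicator of the collisions for which $v'$ or $v_*'$ belongs to $\{G>\Lambda\}\cup(\R^3\setminus\BB_\Lambda)$. Then $G'G_*'-(F_n^\Lambda)'(F_n^\Lambda)_*'\le\chi\,G'G_*'$. By \eqref{Ark} and $G/(1+F_n)\le\min\{G,1\}$,
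\[
\frac{\chi\,G'G_*'}{1+F_n}\le\frac{d(GG_*,G'G_*')}{\log L}+L\min\{G,1\}\,(G-F_n^{\Lambda_1})_*+L\chi\,(F_n^{\Lambda_1})_* .
\]
We multiply by $B_n$ and integrate over $\CO_R\times\R^3\times\mathbb S^2$. On the support of the last term, conservation of energy gives $|v'|,|v_*'|<R+\Lambda_1<\Lambda$. Hence $G'>\Lambda$ or $G_*'>\Lambda$ there. By the pre-post collisional change of variables and \eqref{locmom}, this term contributes at most
\[
L\,C_{R,\Lambda_1}\int_{U_R}|\{v:G>\Lambda\}|\le L\,C_{R,\Lambda_1}\Lambda^{-1}.
\]
Using \eqref{Dbound} for the first term, we find that the integral in \eqref{gain} is at most
\[
\frac C{\log L}+L\int_{\CO_R}\min\{G_n,1\}\,\nu_n(G_n-F_n^{\Lambda_1})+L\,C_{R,\Lambda_1}\Lambda^{-1}.
\]
We let $n$, $\Lambda$, $\Lambda_1$ and $L$ tend to infinity, in this order, and use \eqref{loss}.
\end{proof}

\section{Existence of time-periodic solutions}\label{sec5}

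\subsection{Weak limits of the collision terms}
Let $\theta_n=F_n/(1+F_n)\in[0,1]$. After extraction of a subsequence, $\theta_n$ generates a Young measure $(\pi_z)_{z\in\CO}$ on $[0,1]$. That is, for every $h\in C([0,1])$,
\[
h(\theta_n)\to\langle h(\theta)\rangle:=\int_{[0,1]}h(\theta)\dd\pi_z(\theta)\qquad\text{weakly-$*$ in }L^\infty(\CO).
\]
We define
\[
F=\Big\langle\frac\theta{1-\theta}\Big\rangle,\qquad
F^\Lambda=\Big\langle\min\Big\{\frac\theta{1-\theta},\Lambda\Big\}\Big\rangle\one_{\BB_\Lambda}.
\]
Then $F^\Lambda$ is the weak-$*$ limit of $F_n^\Lambda$, and $F^\Lambda$ increases to $F$ as $\Lambda\to\infty$. By \eqref{mom} and monotone convergence,
\begin{equation}\label{Fmom}
\int_\CO(w+|v|^2)F\le C,\qquad\text{and hence}\qquad \nu(F)\in L^1(\CO_R)\quad\text{for every }R .
\end{equation}
The renormalized gain and loss terms are
\[
\Gamma_n^+=\frac{Q_n^+(G_n)}{1+F_n},\qquad \Gamma_n^-=\frac{G_n\,\nu_n(G_n)}{1+F_n}.
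\]

\begin{lem}\label{L5.1}
For every $R\ge1$, one has $Q^+(F)\langle1-\theta\rangle\in L^1(\CO_R)$. For every $h\in C([0,1])$,
\[
h(\theta_n)\Gamma_n^+\rightharpoonup Q^+(F)\langle h(\the\theta)(1-\theta)\rangle,\qquad
h(\theta_n)\Gamma_n^-\rightharpoonup\nu(F)\langle h(\theta)\theta\rangle\qquad\text{weakly in }L^1(\CO_R).
\]
\end{lem}

\begin{proof}
Fix $R$ and $\Lambda$. For large $n$ we have $Q_n^+(F_n^\Lambda)=Q^+(F_n^\Lambda)$ and $\nu_n(F_n^\Lambda)=\nu(F_n^\Lambda)$ on $\CO_R$, and these functions are bounded by $C_{R,\Lambda}$. Also $G_n=F_n$ outside a subset of $\CO_R$ of measure at most $C_R/n$. Proposition \ref{P4.3} therefore gives
\begin{equation}\label{trunc}
\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\Big(\big\|\Gamma_n^+-(1-\theta_n)Q^+(F_n^\Lambda)\big\|_{L^1(\CO_R)}+\big\|\Gamma_n^--\theta_n\nu(F_n^\Lambda)\big\|_{L^1(\CO_R)}\Big)=0 .
\end{equation}
In particular, $\Gamma_n^\pm$ are bounded in $L^1(\CO_R)$ for every $R$. Since
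\[
|\CT\min\{F_n,\Lambda\}|\le(1+\Lambda)(\Gamma_n^++\Gamma_n^-),
\]
Lemma \ref{L2.2}, with the untruncated kernel, shows that $Q^+(F_n^\Lambda)\to Q^+(F^\Lambda)$ and $\nu(F_n^\Lambda)\to\nu(F^\Lambda)$ in $L^1(\CO_R)$. Hence, weakly in $L^1(\CO_R)$,
\[
h(\theta_n)(1-\theta_n)Q^+(F_n^\Lambda)\rightharpoonup Q^+(F^\Lambda)\langle h(\theta)(1-\theta)\rangle,\qquad
h(\theta_n)\theta_n\nu(F_n^\Lambda)\rightharpoonup\nu(F^\Lambda)\langle h(\theta)\theta\rangle .
\]
Taking $h=1$, we get $\int_{\CO_R}Q^+(F^\Lambda)\langle1-\theta\rangle\le\sup_n\|\Gamma_n^+\|_{L^1(\CO_R)}$. Monotone convergence proves the first assertion. By dominated convergence, the two weak limits above converge in $L^1(\CO_R)$, as $\Lambda\to\infty$, to the same expressions with $F$ in place of $F^\Lambda$. Together with \eqref{trunc}, this completes the proof.
\end{proof}

Since $F<\infty$ a.e., we have $\langle1-\theta\rangle>0$ a.e. So $Q^+(F)$ is finite almost everywhere.

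\subsection{Strong convergence}
For the Cauchy problem, Lions \cite{Lions} showed that strong convergence propagates from the initial datum. Here it propagates from $\Sigma_-$.

\begin{lem}\label{L5.2}
The function $F$ has a representative that is a $T$-periodic mild solution of \eqref{BE}. Along a subsequence, $F_n\to F$ a.e. in $\CO$ and $\mu$-a.e. on $\Sigma_+$.
\end{lem}

\begin{proof}
For $j=1,2$, equation \eqref{app-eq} gives
\begin{equation}\label{thetan}
\theta_n^j(Z_s(z))=\Big(\frac{g_n}{1+g_n}\Big)^j(z)+j\int_0^s\big[\theta_n^{j-1}(1-\theta_n)(\Gamma_n^+-\Gamma_n^-)\big](Z_r(z))\dd r .
\end{equation}
By Lemma \ref{L5.1}, the function in square brackets converges weakly in $L^1(\CO_R)$ to $\langle\theta^{j-1}X(\theta)\rangle$, where
\[
X(\theta)=Q^+(F)(1-\theta)^2-\nu(F)\,\theta(1-\theta).
\]
Let $\Sigma^R$ be the set of $z\in\Sigma_-$ such that $\tau(z)\le R$ and $Z_s(z)\in\CO_R$ for $0<s<\tau(z)$. These sets have finite measure, and they exhaust $\Sigma_-$ up to a null set by Lemma \ref{L2.1}. By \eqref{Fub}, the integral in \eqref{thetan} defines a bounded linear map from $L^1(\CO_R)$ to $L^1(\{z\in\Sigma^R,\ 0<s<\tau(z)\})$. For $s=\tau(z)$ it defines a bounded linear map to $L^1(\Sigma^R)$. So we may pass to the weak limit in \eqref{thetan}. After a modification on a null set, we get, for a.e. $z\in\Sigma_-$ and all $s\in[0,\tau(z)]$,
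\begin{equation}\label{thetalim}
\langle\theta^j\rangle(Z_s(z))=\Big(\frac g{1+g}\Big)^j(z)+j\int_0^s\langle\theta^{j-1}X(\theta)\rangle(Z_r(z))\dd r .
\end{equation}
Moreover, $\theta_n^j(Z_{\tau(z)}(z))$ converges weakly in $L^1(\Sigma^R)$ to the value of \eqref{thetalim} at $s=\tau(z)$.

Consider the variance $W=\langle\theta^2\rangle-\langle\theta\rangle^2\ge0$. On $[0,1]$ we have
\[
X'(\theta)=-2Q^+(F)(1-\theta)+\nu(F)(2\theta-1)\le\nu(F).
\]
Therefore, along almost every characteristic,
\[
\CT W=2\langle\theta X\rangle-2\langle\theta\rangle\langle X\rangle
=\iint(\theta-\tilde\theta)\big(X(\theta)-X(\tilde\theta)\big)\dd\pi(\theta)\dd\pi(\tilde\theta)\le2\nu(F)\,W .
\]
By \eqref{Fmom} and \eqref{Fub}, $\nu(F)$ is integrable along almost every characteristic. Since $W=0$ on $\Sigma_-$, Gr\"onwall's inequality gives $W=0$ in $\CO$ and on $\Sigma_+$. Thus $\pi_z$ is the Dirac mass at $\Theta=F/(1+F)$. The weak convergence of $\theta_n$ and $\theta_n^2$ now implies that $\theta_n\to\Theta$ in $L^2(\CO_R)$, and that the exit values converge in $L^2(\Sigma^R)$. A diagonal subsequence converges a.e. in $\CO$ and on $\Sigma_+$.

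For $j=1$, equation \eqref{thetalim} reads $\CT\Theta=(1-\Theta)\Gamma$, where $\Gamma=Q(F,F)/(1+F)$. By Lemma \ref{L5.1} and \eqref{Fub}, both $Q^+(F)/(1+F)$ and $\Gamma$ are integrable along almost every characteristic. Solving this linear equation, we find
\[
1-\Theta(Z_s(z))=\frac1{1+g(z)}\exp\Big(-\int_0^s\Gamma(Z_r(z))\dd r\Big)>0,\qquad 0\le s\le\tau(z).
\]
Hence $F=\Theta/(1-\Theta)$ is bounded and absolutely continuous on almost every characteristic, and
\begin{equation}\label{logF}
\CT\log(1+F)=\Gamma .
\end{equation}
It follows that $Q^+(F)$ and $F\nu(F)$ are integrable along these characteristics, and that \eqref{mild} holds. Since $\Theta<1$, the a.e. convergence of $\theta_n$ is that of $F_n$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Th1}]
Lemma \ref{L5.2} provides the mild solution $F$. The moment bounds in \eqref{bounds} follow from \eqref{Fmom}, \eqref{mom} and Fatou's lemma. Assertion (iii) follows from \eqref{Fmom}, Lemma \ref{L5.1} and \eqref{logF}. Assertion (iv) follows from
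\[
F(Z_s(z))\ge g(z)\exp\Big(-\int_0^s\nu(F)(Z_r(z))\dd r\Big).
\]

We turn to (ii). For $e<\Lambda\le n$ and $y\ge\Lambda$, we have $H_n(y)\ge y(\log\Lambda-1)$. By \eqref{hn} and \eqref{Dbound},
\[
\int_{\Sigma_+}F_n\one_{\{F_n\ge\Lambda\}}\dd\mu\le\frac C{\log\Lambda-1}.
\]
So the outgoing traces are equi-integrable, and their second moments are bounded by \eqref{mom}. Vitali's theorem gives
\begin{equation}\label{tr}
(1+|v|)F_n\to(1+|v|)F\qquad\text{in }L^1(\Sigma_+,{\rm d}\mu).
\end{equation}
The mass balance in Lemma \ref{L3.2} then yields \eqref{massbal}.

Next, $G_n\to F$ a.e. Hence the values of $G_n$ at $v,v_*,v',v_*'$ converge for a.e. $(t,x,v,v_*,\sigma)$. We add $\int_{\Sigma_+}(|v|F_n+e^{-|v|})\dd\mu$ to both sides of \eqref{ent-n}. On the left we apply Fatou's lemma to the non-negative functions $B_n\,d(G_nG_{n*},G_n'G_{n*}')$ and $\mathfrak h_n$. On the right we use \eqref{tr} and dominated convergence, noting that $|g_n\log g_n|\le|g\log g|$. This shows that $F\log F\in L^1(\Sigma_+,{\rm d}\mu)$, which completes (i), and that
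\[
\int_{\T\times\Omega}D(F)+\int_{\Sigma_+}(F\log F-F)\dd\mu\le\int_{\Sigma_-}(g\log g-g)\dd\mu .
\]
In view of \eqref{massbal}, this is \eqref{Hthm}.

Finally, if $E$ and $g$ are independent of $t$, then so is every $F_n$, and so is the limit $F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor1}]
In cases (a) and (b), let $w_0(x)=T^{-1}\int_0^T|E(t,x)|^2\dd t$. In case (a) this function is positive on $\overline\Omega$, and in case (b) it is a positive multiple of $|E_0|^2$. In both cases,
\[
x\cdot E\ge0,\qquad |E|+|\partial_tE|\le C\sqrt{w_0}\qquad\text{on }\T\times\overline\Omega .
\]
The function $a_0(t,x)=-\int_0^t(|E(s,x)|^2-w_0(x))\dd s$ is periodic and of class $C^1$, and $|\nabla_xa_0|\le C\sqrt{w_0}$. For $\psi=a_0+(\kappa x+E)\cdot v$ with a large constant $\kappa$, we obtain
\begin{align*}
\CT\psi&=\kappa|v|^2+\kappa\,x\cdot E+w_0+(\partial_tE+\nabla_xa_0)\cdot v+\nabla_xE:v\otimes v\\
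&\ge(\kappa-C)|v|^2+w_0-C\sqrt{w_0}\,|v|\ \ge\ |v|^2+\tfrac12w_0 .
\end{align*}
So $E$ is non-confining with $w=w_0/2$.

In case (c), let $m(t)=\min_{\overline\Omega}e\cdot E(t,\cdot)$. This is a continuous function with mean $\overline m>0$. For
\[
\psi=(x+\kappa e)\cdot v-\kappa\int_0^t(m(s)-\overline m)\dd s
\]
and $\kappa$ large, we get $\CT\psi\ge|v|^2+x\cdot E+\kappa\overline m\ge|v|^2+1$. So $E$ is non-confining with $w=1$.
\end{proof}

\appendix
\section{Analytic tools}\label{app}

The first tool is Serre's compensated integrability, in dimension four.

\begin{lem}[{\cite[Theorem 2.3]{Serre}}]\label{LA.1}
Let $\mathcal A$ be an integrable and compactly supported field of symmetric positive semi-definite $4\times4$ matrices on $\R^4$. Suppose that its row-wise divergence is a finite measure, of total mass $\|{\rm Div}\,\mathcal A\|_{\mathcal M}$. Then
\[
\int_{\R^4}(\det\mathcal A)^{1/3}\le C\,\|{\rm Div}\,\mathcal A\|_{\mathcal M}^{4/3}
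\]
with an absolute constant $C$.
\end{lem}

The theorem in \cite{Serre} is stated on a bounded convex set, with an additional term for the normal trace. To obtain the form above, apply it to a mollification of $\mathcal A$ on a large ball and use Fatou's lemma.

The second tool is the velocity averaging lemma.

\begin{lem}[{\cite{DLM,PS}}]\label{LA.2}
Let $U\subset\R\times\R^3$ be open and let $f_j$ be bounded in $L^\infty(U\times\R^3)$. Suppose that
\[
(\partial_t+v\cdot\nabla_x)f_j=h_j+\nabla_v\cdot\widetilde h_j,
\]
where $h_j$ and $\widetilde h_j$ are bounded in $L^1_{\rm loc}(U\times\R^3)$. Then, for every $\varphi\in C_c^\infty(\R^3)$, the sequence $\int f_j\varphi\dd v$ is relatively compact in $L^1_{\rm loc}(U)$.
\end{lem}

This is a special case of the $L^q$ averaging lemma of \cite{PS}, in which the right-hand side may contain one derivative in $(t,x)$ and any number of derivatives in $v$ of a relatively compact family in $L^q$. Indeed, after localization, $h_j$ and $\widetilde h_j$ are relatively compact in $W^{-1,q}(\R^7)$ for $1<q<7/6$.

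\end{document}
```

*Typographical correction: in the display of Lemma 5.1, `h(\the\theta)` should read `h(\theta)`.*
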